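# Zariski decompositions and the canonical class along the non-nef locus

Claude

*Autonomous unpublished manuscript*

*Abstract*: the positive part of Boucksom's divisorial Zariski decomposition is in general only nef in codimension 1, and its coefficients may be irrational. We show that on a projective manifold $X$ both defects come from $K_X$-positive curves lying in the non-nef locus. If the non-nef locus of a pseudo-effective line bundle contains no such curve, then its negative part is rational and can be contracted, and its positive part is nef on a modification. No bigness, effectivity or global sign of $K_X$ is assumed. In particular, every pseudo-effective line bundle on a projective manifold with nef anticanonical class has a rational Zariski decomposition, in any dimension. The existence statement extends to klt boundaries and to positive real combinations of pseudo-effective line bundles. It fails for log canonical boundaries and for arbitrary real classes. For classes which are not big, the proof uses a recent theorem of OpenAI on klt singularities.

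## 1. Introduction

Zariski [Zar62] split an effective divisor on a projective surface into a nef part and a negative part, both with rational coefficients. Boucksom [Bou02], and Nakayama [Nak04] in the algebraic setting, extended this to a decomposition $\alpha=Z(\alpha)+\{N(\alpha)\}$ of any pseudo-effective class in any dimension. It is built from the minimal multiplicities $\nu(\alpha,x)$, which are positive exactly on the non-nef locus $E_{nn}(\alpha)$.

Two features of the surface case are lost: $Z(\alpha)$ is only nef in codimension 1, and $N(\alpha)$ need not be rational when $\alpha$ is. Boucksom recovers rationality on surfaces and on hyper-Kähler manifolds. Let us say that $\alpha$ *admits a Zariski decomposition* if $Z(p^*\alpha)$ is nef for some smooth modification $p$. In general neither rationality nor the existence of such a modification can be expected, by examples of Cutkosky [Cut86], Nakayama [Nak04] and Lesieutre [Les14].

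We give a criterion which restores both features and only involves the non-nef locus. Let $X$ be a projective manifold, and let $\mathcal E^+\subset NS(X)_{\mathbf R}$ be the convex cone generated by the pseudo-effective line bundles. It contains all big classes of $NS(X)_{\mathbf R}$, all effective $\mathbf R$-divisors and all rational pseudo-effective classes. Our main result, theorem 4.1, contains the following statement.

> *Let $\alpha\in\mathcal E^+$, and assume that $K_X\cdot C\le 0$ for every curve $C\subset E_{nn}(\alpha)$. Then $\alpha$ admits a Zariski decomposition, which is rational if $\alpha$ is. Its positive part comes from a nef class on a birational model of $X$ on which exactly the components of $N(\alpha)$ are contracted.*

More generally, it suffices that $(K_X+\Delta)\cdot C\le a\,\alpha\cdot C$ on these curves, for some klt boundary $\Delta$ and some $a\ge0$.

The condition is automatic when $-K_X$ is nef. The rationality of the decomposition and of the volume ([Bou02], 4.11 and 4.12) thus passes from projective hyper-Kähler manifolds to all these manifolds, with "nef on a modification" in place of "nef in codimension 1". We also show that the decomposition is then piecewise linear on every rational polytope of pseudo-effective classes. On an arbitrary $X$, a big class can fail to have a Zariski decomposition only if the non-nef locus of $Z(\alpha)$ contains a $K_X$-positive curve.

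The closest earlier results concern adjoint classes. The big klt case is due to Birkar, Cascini, Hacon and McKernan [BCHM10]. The preprint [OAI26a] constructs minimal models of generalized log canonical $\mathbf Q$-pairs, and [HW26], [HL26] treat Kähler pairs. When $-K_X$ is nef, this covers big classes and sums of a nef and an effective $\mathbf Q$-divisor. A general pseudo-effective line bundle is not known beforehand to be of this form. For trivial canonical class, Druel [Dru11] studied the contraction of negative parts, and Matsushita and Zhang [MZ13] treated effective divisors on hyper-Kähler manifolds. In another direction, Tosatti [Tos26] has proved the orthogonality of the divisorial decomposition on all compact Kähler manifolds.

The classes we consider need not be adjoint. Every nef line bundle satisfies our assumption, so a big one need not even have a finitely generated section ring. The point of section 3 is that the perturbations $\alpha+tH$, with $H$ ample, nevertheless become adjoint one short interval at a time, on successive models.

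To reach $t=0$ we bound Cartier indices on these models. For big classes we adapt the local volume argument of Han, Qi and Zhuang [HQZ25], and only published results are used. For the other classes we adapt the argument given for $K_X$ in [OAI26a], and we use the local phase theorem of that preprint (theorem 2.6 below) without reproving it. The final discreteness argument is in the style of Shokurov's rationality of nef polytopes. We do not treat non-projective manifolds or transcendental classes.

## 2. Technical preliminaries

Throughout, $X$ is a complex projective manifold of dimension $n\ge2$ and $H$ is a very ample divisor. All classes lie in $NS(X)_{\mathbf R}$, and we often write a divisor for its class. We set $\alpha_t:=\alpha+tH$. References to [Bou02] follow the numbering of the arXiv text.

### 2.1 Valuations and minimal multiplicities

A *valuation* will mean $v=c\,\mathrm{ord}_E$, where $c>0$ and $E$ is a prime divisor on a smooth projective modification $p:W\to X$. It is *integral* if $c$ is an integer. If $D$ is an $\mathbf R$-Cartier divisor on a projective birational model $Y$ of $X$, then $v(D)$ denotes $c$ times the coefficient of $E$ in a pull-back of $D$. The log discrepancy of a pair $(Y,B)$ is written $A_{Y,B}(v)$, and $A_Y:=A_{Y,0}$. The pair is klt if this function is positive.

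An effective $\mathbf R$-divisor with multiplicities at most 1 on a manifold is log canonical. Hence
$$v(G)\le (G\cdot H^{n-1})\,A_X(v)\qquad\text{for all }G\ge0.\tag{2.1}$$

For a pseudo-effective class $\alpha$, we set $\nu(\alpha,v):=c\,\nu(p^*\alpha,E)$. By [Bou02], 3.2 and 3.7, this function of $\alpha$ is convex, homogeneous and lower semi-continuous, and it vanishes on nef classes. Thus $\nu(\alpha_t,v)$ increases to $\nu(\alpha,v)$ as $t$ decreases to 0.

If $\alpha$ is big and $T\in\alpha$ is a positive current with minimal singularities, then $p^*T$ has minimal singularities too. By [Bou02], 3.8, $\nu(\alpha,v)$ is then equal to $v(T):=c\,\nu(p^*T,E)$. It follows, for every pseudo-effective $\alpha$, that $\nu(\alpha,v)$ does not depend on $W$ and that $\nu(\alpha,\mathrm{ord}_x)=\nu(\alpha,x)$. Applying (2.1) to effective divisors in the classes $\alpha_t$, we get
$$0\le\nu(\alpha,v)\le(\alpha\cdot H^{n-1})\,A_X(v).\tag{2.2}$$

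### 2.2 Uniform approximation by ideals

The stabilization in the next lemma goes back to Hacon [Hac04]; see also [Leh14].

**Lemma 2.1.** *Let $\alpha$ be pseudo-effective. For each integer $s\ge1$ there are a non-zero ideal sheaf $\mathcal I_s$ and $t_s>0$ such that*
$$v(\mathcal I_s)\le s\,\nu(\alpha_t,v)\le v(\mathcal I_s)+A_X(v)$$
*for all $v$ and all $0\le t\le t_s$. Moreover, there are line bundles $G_s$, with $c_1(G_s)-s\alpha$ bounded, such that $G_s\otimes\mathcal I_s$ is globally generated.*

*Proof*: choose $G_s$ so that the class $G_s-s\alpha-K_X-(n+1)H$ is ample and remains in a bounded set. For $0<t\le1/s$, let $T_t\in\alpha_t$ be a positive current with minimal singularities. By Nadel's theorem, $\mathcal O(G_s-jH)\otimes\mathcal I(sT_t)$ has no higher cohomology for $1\le j\le n$. Castelnuovo–Mumford regularity shows that $G_s\otimes\mathcal I(sT_t)$ is globally generated.

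The multiplier ideals $\mathcal I(sT_t)$ decrease when $t$ decreases. Their spaces of twisted sections lie in the finite dimensional space $H^0(X,G_s)$, so the ideals are equal to a fixed $\mathcal I_s$ for $t$ small. For any closed positive current $T$, the Ohsawa–Takegoshi theorem and the change of variables formula give
$$v(\mathcal I(T))\le v(T)\le v(\mathcal I(T))+A_X(v)$$
(cf. [BFJ08]). This proves the inequalities for small $t>0$, and they pass to the limit at $t=0$, qed.

**Lemma 2.2.** *Let $\alpha$ be pseudo-effective and $\delta>0$. The class $\alpha_\delta$ contains an effective $\mathbf R$-divisor $G$ such that $v(G)\le\nu(\alpha,v)+\delta A_X(v)$ for all $v$. Given $x\notin E_{nn}(\alpha)$, one can choose $G$ not passing through $x$.*

*Proof*: let $D$ be the divisor of a general section of $G_s\otimes\mathcal I_s$. On a log resolution of $\mathcal I_s$ its moving part is smooth, so $v(D)\le v(\mathcal I_s)+A_X(v)$.

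Take $s\ge2/\delta$ so large that $\alpha_\delta-\frac1sG_s$ is ample. Represent this class by a positive combination $G'$ of general very ample divisors, whose coefficients have sum at most $\delta/2$. Then $G=\frac1sD+G'$ satisfies the inequality. If $\nu(\alpha,x)=0$, then $\mathcal I_s$ is trivial at $x$, and $G$ avoids $x$, qed.

### 2.3 Models

We will use the negativity lemma ([KM98], 3.39). Let $g$ be a birational morphism of normal projective varieties and $F$ an $\mathbf R$-Cartier divisor with $-F$ relatively nef and $g_*F\ge0$. Then $F\ge0$, and every fibre meeting the support of $F$ is contained in it.

A *model* of $X$ will be a birational map $\phi:X\dashrightarrow Y$ to a normal projective $\mathbf Q$-factorial variety such that $\phi^{-1}$ contracts no divisor. We always denote by $p:W\to X$ and $q:W\to Y$ a common resolution. For an $\mathbf R$-divisor $D$ on $X$, set
$$D_Y:=\phi_*D,\qquad F_Y(D):=p^*D-q^*D_Y,\qquad e_Y(D,v):=v(F_Y(D)).$$
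The divisor $F_Y(D)$ is $q$-exceptional, linear in $D$, and rational when $D$ is. By the negativity lemma it vanishes if $D\equiv0$. Thus $\beta_Y$, $F_Y(\beta)$ and $e_Y(\beta,v)$ make sense for a class $\beta$.

We say that $Y$ is *adapted* to $\beta$ if $\beta_Y$ is nef and $F_Y(\beta)\ge0$. It is a *minimal model* of $\beta$ if, in addition, $e_Y(\beta,\mathrm{ord}_D)>0$ for every prime $D$ contracted by $\phi$.

**Lemma 2.3.** *Let $Y$ be a model and $\beta$ a pseudo-effective class.*

(i) *We have $e_Y(\beta,v)\le\nu(\beta,v)$ for all $v$.*

(ii) *If $Y$ is adapted to $\beta$, then equality holds. Hence $N(p^*\beta)=F_Y(\beta)$, and $Z(p^*\beta)=q^*\beta_Y$ is nef.*

*Proof*: take $G\in\beta_\delta$ as in lemma 2.2. Since $G_Y$ is effective, we have $e_Y(\beta_\delta,v)\le v(G)$, and (i) follows by letting $\delta\to0$. In (ii), $p^*\beta$ is the sum of a nef class and the effective divisor $F_Y(\beta)$, which gives the opposite inequality, qed.

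In particular $e_Y(H,v)\le0$, so that
$$e_Y(\alpha_s,v)\ge e_Y(\alpha_t,v)\qquad\text{for }s\le t.\tag{2.3}$$
We measure the failure of equality in (i) by
$$d_Y(\beta):=\sup_v\frac{\nu(\beta,v)-e_Y(\beta,v)}{A_X(v)}.$$
This number is finite, by (2.2) and by (2.1) applied on $W$.

### 2.4 Results from the minimal model program

**Theorem 2.4** ([BCHM10], 1.2, 3.8.1 and 3.8.2). *Let $(Y,B)$ be a projective $\mathbf Q$-factorial klt pair of dimension $n$, with $B$ an effective $\mathbf R$-divisor.*

(i) *If $B$ is big and $K_Y+B$ is pseudo-effective, there is a birational contraction $Y\dashrightarrow Y'$, with $Y'$ projective and $\mathbf Q$-factorial, such that $K_{Y'}+B_{Y'}$ is nef. One has $A_{Y',B_{Y'}}\ge A_{Y,B}$, with strict inequality on contracted divisors.*

(ii) *Every $(K_Y+B)$-negative extremal ray of $\overline{NE}(Y)$ contains a curve $C$ with $(K_Y+B)\cdot C\ge-2n$. If $B$ is big, there are finitely many such rays.*

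### 2.5 Two theorems on klt singularities

The volume of a valuation $v$ centred at a closed point $y\in Y$ is
$$\mathrm{vol}(v):=\lim_{\lambda\to\infty}\frac{n!}{\lambda^n}\dim\mathcal O_{Y,y}/\{f:\ v(f)>\lambda\}.$$
For $Y$ klt, the local volume $\widehat{\mathrm{vol}}(y,Y)$ is the infimum of $A_Y(v)^n\,\mathrm{vol}(v)$ over these $v$. Divisorial valuations suffice here by [LX20].

**Theorem 2.5** ([XZ21], 1.3 and 1.4). *The Cartier index at $y$ of a $\mathbf Q$-Cartier Weil divisor on a klt $n$-fold $Y$ is at most $n^n/\widehat{\mathrm{vol}}(y,Y)$.*

The second statement is needed only for classes which are not big. It is also used in [HW26].

**Theorem 2.6** (Local phase theorem, [OAI26a], section 3). *Let $(V_i,o_i)$ be a sequence of algebraic Gorenstein klt germs at closed points, all of dimension $n\ge2$. Let $\gamma_i$ be an automorphism of finite order of an affine representative of $V_i$. Assume that $\gamma_i$ fixes $o_i$, and that some generator of the canonical sheaf at $o_i$ is an eigenvector of $\gamma_i$.*

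*After passing to a subsequence, there are an integer $\ell\ge1$ and divisorial valuations $w_i$ centred at $o_i$, with $A_{V_i}(w_i)$ bounded, such that*
$$w_i(h)\equiv\ell\theta\pmod{\mathbf Z}$$
*for every non-zero rational function $h$ satisfying $\gamma_i^*h=e^{2\pi\sqrt{-1}\,\theta}h$.*

We will apply it to the following covers. Let $y$ be a closed point of a klt variety $Y$, and let $\Gamma$ be a finite subgroup of the class group of $\mathcal O_{Y,y}$ containing $K_Y$. Write $\Gamma$ as a direct sum of cyclic groups, generated by divisors $D_l$ of order $n_l$. On a small affine neighbourhood $U$ of $y$ we have $n_lD_l=\mathrm{div}(g_l)$, and we set
$$V:=\mathrm{Spec}_U\bigoplus_{0\le m_l<n_l}\mathcal O_U\Big(\sum m_lD_l\Big)z^m,\qquad z_l^{n_l}=g_l.$$

This cover is étale in codimension 1, and it is normal because its summands are reflexive. A homogeneous element of non-zero degree vanishes over $y$, since its degree is a non-trivial class. There is thus a single point $o$ over $y$, and $V$ is irreducible. By the ramification formula ([KM98], 5.20), $V$ is klt and $A_V(w)=A_Y(w|_{\mathbf C(Y)})$.

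The characters of $\Gamma$ act on $V$ and fix $o$. A divisor $D$ whose class lies in $\Gamma$ becomes principal near $o$, with an equation on which each character $\gamma$ acts by the scalar $\gamma(D)$. Taking $D=K_Y$, we see that $V$ is Gorenstein near $o$ and has a canonical generator which is an eigenvector of every $\gamma$.

## 3. Minimal models of the perturbed classes

In this section $\alpha$ is any pseudo-effective class satisfying the following condition.

$(*)$ *There are $a\ge0$ and an effective $\mathbf R$-divisor $\Delta$, with $(X,\Delta)$ klt, such that $M:=a\alpha-K_X-\Delta$ is non-negative on every irreducible curve contained in $E_{nn}(\alpha)$.*

We choose $H$ so that $M+H$ and $\alpha+H$ are ample. Since $(X,(1+\varepsilon)\Delta)$ is klt for small $\varepsilon$, we can fix $\kappa>0$ with $A_{X,\Delta}\ge2\kappa A_X$.

### 3.1 From the non-nef locus to the whole manifold

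Outside the non-nef locus, the negativity of $M$ can be absorbed by the positive part of $\alpha_t$.

**Lemma 3.1.** *Let $t>0$, let $Y$ be a minimal model of $\alpha_t$, and set $P:=q^*\alpha_{t,Y}$. Then $p^*M+\frac1tP$ is nef.*

*Proof*: let $C\subset W$ be an irreducible curve. If $p(C)$ is a point or lies in $E_{nn}(\alpha)$, both terms are non-negative on $C$.

Otherwise, for $0<\delta\le t$, lemma 2.2 gives an effective $G\in\alpha_\delta$ which does not contain $p(C)$. By (2.3) we have
$$p^*G\ge F_Y(\alpha_\delta)\ge F_Y(\alpha_t)\ge0.$$
The divisor $p^*G-F_Y(\alpha_t)$ is therefore effective and does not contain $C$. Its class is $P-(t-\delta)p^*H$. Letting $\delta\to0$, we find
$$\tfrac1tP\cdot C\ge p^*H\cdot C\ge-p^*M\cdot C,$$
qed.

The coefficient $1/t$ is large. However, $P$ is pulled back from $Y$, so it has no effect on the singularities of a pair on $Y$.

**Lemma 3.2.** *Let $t>0$ and let $Y$ be a minimal model of $\alpha_t$.*

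(i) *We have $A_Y\ge A_{X,\Delta}$. In particular $Y$ is klt.*

(ii) *Let $m\ge2/t$, and let $G$ be an effective $\mathbf R$-divisor on $Y$ with $v(G)<A_{X,\Delta}(v)$ for all $v$. There is a klt pair $(Y,B)$, with $B$ effective and big, such that*
$$K_Y+B\equiv a\alpha_Y+m\alpha_{t,Y}+G.$$

*Proof*: by lemma 3.1, an $\mathbf R$-divisor $Q$ representing $p^*M+mP$ is nef and big. Define $\Theta$ by
$$K_W+\Theta=p^*(K_X+\Delta)-aF_Y(\alpha).$$
Since $F_Y(\alpha)\ge0$ by (2.3), we have $A_{W,\Theta}\ge A_{X,\Delta}$. Moreover $q_*\Theta=\Delta_Y\ge0$, and
$$K_W+\Theta+Q\equiv q^*(a\alpha_Y+m\alpha_{t,Y}).$$
The negativity lemma gives both $K_W+\Theta+Q=q^*(K_Y+\Delta_Y+q_*Q)$ and $q^*q_*Q\ge Q$. Hence $K_W+\Theta\ge q^*K_Y$, which proves (i).

For (ii), the log discrepancies of $(W,\Theta+q^*G)$ are positive. The nef and big divisor $Q$ is numerically the sum of an ample divisor and an arbitrarily small multiple of a fixed effective one. We can thus find an effective $Q'\equiv Q$ such that $(W,\Theta+q^*G+Q')$ still has positive log discrepancies. The divisor $B:=\Delta_Y+G+q_*Q'$ is effective and big. By the negativity lemma,
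$$q^*(K_Y+B)=K_W+\Theta+q^*G+Q',$$
so $(Y,B)$ is klt and has the required class, qed.

### 3.2 Existence of minimal models

**Proposition 3.3.** *For every $0<t_0<1$, the class $\alpha_{t_0}$ has a minimal model $Y$. Moreover, a positive multiple of $\alpha_{t_0,Y}$ is the class of $K_Y+B$ for a klt pair $(Y,B)$.*

*Proof*: set $\tau:=t_0/2$. Choose an effective $G\in\alpha_\tau$, and $\varepsilon>0$ such that $(X,\Delta+\varepsilon G)$ is klt.

Suppose that $Y$ is a minimal model of $\alpha_t$ for some $t\ge t_0$. By (2.3), $e_Y(\alpha_\tau,v)\ge0$, that is, $v(G_Y)\le v(G)$. Lemma 3.2 thus applies to $\varepsilon G_Y$. For each $m\ge2/t$ it gives a klt pair with big boundary such that
$$K_Y+B\equiv(a+m+\varepsilon)\,\alpha_{s,Y},\qquad t-s=\frac{at+\varepsilon(t-\tau)}{a+m+\varepsilon}>0.\tag{3.1}$$

Here $s>0$, so $K_Y+B$ is big. Let $Y\dashrightarrow Y'$ be given by theorem 2.4 (i). Then $\alpha_{s,Y'}$ is nef, and
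$$e_{Y'}(\alpha_s,\cdot)\ge e_Y(\alpha_s,\cdot)\ge e_Y(\alpha_t,\cdot).$$
The first inequality is strict on the newly contracted divisors. Hence $Y'$ is a minimal model of $\alpha_s$.

The step $t-s$ tends to 0 as $m\to\infty$. For $m=2/t$ it is at least $c:=\varepsilon\tau/(a+\tau^{-1}+\varepsilon)$, which depends neither on $t$ nor on $Y$. Every step of length at most $c$ is therefore possible. Starting from $t=1$ and $Y=X$, we reach $t_0$ in finitely many steps, qed.

### 3.3 Short negative curves

**Lemma 3.4.** *Let $Y$ be a minimal model of $\alpha_t$ for some $t>0$, and assume that $\alpha_Y$ is not nef. Then there is a curve $C\subset Y$ with $\alpha_Y\cdot C<0$ such that*
$$\beta_Y\cdot C\ge-\frac{2n}{\kappa}\,d_Y(\beta)$$
*for every pseudo-effective class $\beta$ on $X$.*

*Proof*: by (2.3), we may decrease $t$ to the least value for which $\alpha_{t,Y}$ is nef. This value is positive. The construction of (3.1), with any $0<\tau<t$, and theorem 2.4 (ii) give $s<t$ such that $\alpha_{s,Y}$ is negative on only finitely many extremal rays.

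If $\alpha_{t,Y}$ were positive on all these rays, we could decrease $t$ further. So it vanishes on one of them, say $R$. Then $H_Y$ is positive on $R$, and $\alpha_Y$ is negative on $R$.

Let $C$ be a curve in $R$ of least degree with respect to an ample Cartier divisor. By theorem 2.4 (ii), we have $(K_Y+B)\cdot C\ge-2n$ for *every* klt pair $(Y,B)$. Since $(a\alpha_Y+m\alpha_{t,Y})\cdot C\le0$, each divisor $G$ allowed in lemma 3.2 satisfies $G\cdot C\ge-2n$.

Now let $\beta$ be pseudo-effective with $d_Y(\beta)\le\kappa$, and take $G\in\beta_\delta$ as in lemma 2.2. Then
$$v(G_Y)=v(G)-e_Y(\beta,v)-\delta e_Y(H,v)\le\big(\kappa+\delta+\delta d_Y(H)\big)A_X(v).$$
This is less than $A_{X,\Delta}(v)$ when $\delta$ is small. Hence $\beta_{\delta,Y}\cdot C\ge-2n$, and in the limit $\beta_Y\cdot C\ge-2n$. The general inequality follows by homogeneity, qed.

## 4. The Zariski decomposition

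### 4.1 The main theorem

**Theorem 4.1.** *Let $X$ be a projective manifold, and let $\alpha\in\mathcal E^+$ satisfy $(*)$. Then there is a birational contraction $X\dashrightarrow Y$ to a projective $\mathbf Q$-factorial klt variety, with $A_Y\ge A_{X,\Delta}$, such that:*

(i) *$\alpha_Y$ is nef;*

(ii) *the contracted divisors are exactly the components of $N(\alpha)$;*

(iii) *on a common resolution, $Z(p^*\alpha)=q^*\alpha_Y$ and $N(p^*\alpha)=F_Y(\alpha)$.*

*In particular $\alpha$ admits a Zariski decomposition. If $\alpha$ is rational, so are $N(p^*\alpha)$ and $N(\alpha)$.*

We first put a class $\alpha\in\mathcal E^+$ in a convenient form. Let $S$ be the smallest rational subspace containing $\alpha$. By definition $\alpha$ lies in a rational polyhedral cone of pseudo-effective classes. By minimality of $S$, it is interior, relative to $S$, to the intersection of this cone with $S$. We can therefore write
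$$\alpha=r_1L_1+\dots+r_kL_k,\qquad r_j>0,\tag{4.1}$$
where the $L_j$ are pseudo-effective integral divisors whose classes form a basis of $S$. Again by minimality, the $r_j$ are linearly independent over $\mathbf Q$.

### 4.2 A countability lemma

The following argument is given for the canonical class in [OAI26a].

**Lemma 4.2.** *Let $\alpha$ be pseudo-effective. Let $\Lambda$ be the set of limits of convergent sequences $\nu(\alpha,v_i)$, where the $v_i$ are integral valuations and $\sup_iA_X(v_i)<\infty$. Then $\Lambda$ is countable.*

*Proof*: choose a countable algebraically closed field $\mathbf k\subset\mathbf C$ over which $X$ and all the ideals $\mathcal I_s$ of lemma 2.1 are defined. Suppose that $A_X(v_i)\le c$ and $\nu(\alpha,v_i)\to\lambda$.

For each non-zero $f\in\mathbf k(X)$, the integers $v_i(f)$ are bounded by (2.1). After a diagonal extraction, each of these sequences is eventually constant. The limits define an integer-valued valuation $w$ of the field $\mathbf k(X)$, trivial on $\mathbf k$.

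We also have $v_i(\mathfrak a)\to w(\mathfrak a)$ for any non-zero ideal $\mathfrak a$ on a projective modification defined over $\mathbf k$. Indeed, choose a line bundle $G$ generated by sections $h_l$ such that $G\otimes\mathfrak a$ is generated by sections $f_j$, all defined over $\mathbf k$. Then
$$v(\mathfrak a)=\min_jv(f_j/h_0)-\min_lv(h_l/h_0).$$

In particular $w(K_{W/X})\le c$ for every smooth projective modification $W$ over $\mathbf k$. Choose $W$ for which this integer is maximal. The centre of $w$ on $W$ has codimension at most 1, since otherwise a resolution of its blow-up would increase $w(K_{W/X})$. Thus $w$ is trivial or an integral multiple of the order along a prime divisor defined over $\mathbf k$.

There are only countably many such $w$. Finally, lemma 2.1 gives $w(\mathcal I_s)\le s\lambda\le w(\mathcal I_s)+c$ for all $s$, so $w$ determines $\lambda$, qed.

### 4.3 Bounding the Cartier indices

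**Proposition 4.3.** *Let $\alpha\in\mathcal E^+$ be written as in (4.1), and let $\kappa>0$. Let $Y_i$ be a sequence of models with $A_{Y_i}\ge\kappa A_X$ and $d_{Y_i}(\alpha)\to0$. Then:*

(i) *there is a constant $c$ such that $|e_{Y_i}(L_j,v)|\le cA_X(v)$ for all $i,j,v$;*

(ii) *there is an integer $r\ge1$ such that $rL_{j,Y_i}$ is Cartier for all $i,j$.*

*Proof*: we write $e_i$ for $e_{Y_i}$. The upper bound in (i) follows from lemma 2.3 and (2.2). The lower bound then follows from
$$\sum_jr_je_i(L_j,v)=e_i(\alpha,v)\ge-d_{Y_i}(\alpha)A_X(v),$$
because the $r_j$ are positive.

To prove (ii), suppose first that $\alpha$ is big. Write $\alpha=\tau H+\beta$ with $\tau>0$ and $\beta$ pseudo-effective. The argument just given shows that $e_i(H,v)\ge-c_1A_X(v)$. By (2.1), every $D\in|mH|$ therefore satisfies
$$v(D_{Y_i})=v(D)-m\,e_i(H,v)\le c_2\,m\,A_{Y_i}(v),$$
with $c_2$ independent of $i$, $m$, $D$ and $v$.

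Let $v$ be centred at a closed point $y\in Y_i$, and let $m$ be such that $mH_{Y_i}$ is Cartier. Trivializing this divisor near $y$, we get an injection
$$H^0(X,mH)\longrightarrow\mathcal O_{Y_i,y}/\{f:\ v(f)>c_2mA_{Y_i}(v)\}.$$
Letting $m\to\infty$, we find $\widehat{\mathrm{vol}}(y,Y_i)\ge c_2^{-n}H^n$. Theorem 2.5 now gives (ii).

In the general case, suppose that (ii) fails. After extraction, there are closed points $y_i\in Y_i$ at which the divisors $L_{j,Y_i}$ generate subgroups of the local class groups of order tending to infinity. Let $\Gamma_i$ be the finite group generated by these divisors and $K_{Y_i}$, and let $(V_i,o_i)$ be the cover of section 2.5. Evaluating the characters of $\Gamma_i$ on the $L_{j,Y_i}$, we obtain finite subgroups
$$\Sigma_i\subset(\mathbf R/\mathbf Z)^k,\qquad|\Sigma_i|\to\infty.$$

There are non-zero elements of $\Sigma_i$ tending to 0. We extract again so that their directions converge. The limits of sequences $\theta_i\in\Sigma_i$ then form a closed subgroup containing a non-trivial one-parameter subgroup. Hence this subgroup contains a circle, the image of $\mathbf Ru$ for some non-zero $u\in\mathbf Z^k$.

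Let $\sigma$ be an arbitrary real number. Choose characters $\gamma_i$ of $\Gamma_i$ whose images $\theta_i\in\Sigma_i$ tend to $\sigma u$. Apply theorem 2.6, and let $v_i$ be the restriction of $w_i$ to $\mathbf C(X)$. It is integral, since the functions of $\mathbf C(X)$ are invariant. Moreover, the numbers
$$A_X(v_i)\le\kappa^{-1}A_{Y_i}(v_i)=\kappa^{-1}A_{V_i}(w_i)$$
are bounded.

As $L_j$ is Cartier on $X$, $v_i(L_j)$ is an integer. Applying theorem 2.6 to the equation of $L_{j,Y_i}$ on $V_i$, we get
$$e_i(L_j,v_i)=v_i(L_j)-v_i(L_{j,Y_i})\equiv-\ell\,\theta_{i,j}\pmod{\mathbf Z}.$$
By (i) we may assume that the left-hand side converges, to some $x_j\in-\ell\sigma u_j+\mathbf Z$. Since $d_{Y_i}(\alpha)\to0$, we have
$$\sum_jr_jx_j=\lim_ie_i(\alpha,v_i)=\lim_i\nu(\alpha,v_i)\in\Lambda.$$

Thus for every $\sigma\in\mathbf R$ there is an integer $\ell\ge1$ such that
$$-\ell\sigma\sum_jr_ju_j\in\Lambda+\sum_j\mathbf Zr_j.$$
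The right-hand side is countable by lemma 4.2. On the other hand $\sum r_ju_j\ne0$, because the $r_j$ are independent over $\mathbf Q$. This is a contradiction, qed.

### 4.4 Proof of theorem 4.1

By proposition 3.3, there are minimal models $Y_i$ of classes $\alpha_{\tau_i}$ with $\tau_i\to0$. Lemma 3.2 gives $A_{Y_i}\ge A_{X,\Delta}\ge\kappa A_X$. By lemma 2.3 and (2.3),
$$\nu(\alpha_{\tau_i},v)\le e_{Y_i}(\alpha,v)\le\nu(\alpha,v).$$
By lemma 2.1, the outer terms differ by at most $A_X(v)/s$ once $\tau_i\le t_s$. Hence $d_{Y_i}(\alpha)\to0$, and proposition 4.3 applies. In particular the numbers $d_{Y_i}(L_j)$ are bounded.

We claim that $\alpha_{Y_i}$ is nef for $i$ large. If not, lemma 3.4 gives curves $C_i\subset Y_i$ along a subsequence, such that the numbers $L_{j,Y_i}\cdot C_i$ are bounded from below and
$$0>\sum_jr_j\,L_{j,Y_i}\cdot C_i=\alpha_{Y_i}\cdot C_i\ge-\frac{2n}{\kappa}\,d_{Y_i}(\alpha).$$
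The numbers $L_{j,Y_i}\cdot C_i$ are then bounded from above as well. They lie in $\frac1r\mathbf Z$, so they take finitely many values. The same is therefore true of the negative numbers $\alpha_{Y_i}\cdot C_i$. But these tend to 0, and this contradiction proves the claim.

By (2.3), $Y:=Y_i$ is a minimal model of $\alpha$ for $i$ large, and lemma 2.3 gives (iii). For a prime $D\subset X$, the number $\nu(\alpha,D)=e_Y(\alpha,\mathrm{ord}_D)$ is positive if $D$ is contracted, and zero otherwise because $F_Y(\alpha)$ is $q$-exceptional. This is (ii). Finally, $F_Y(\alpha)$ and $N(\alpha)=p_*F_Y(\alpha)$ are rational when $\alpha$ is, qed.

## 5. Consequences and examples

### 5.1 Non-nef locus and volume

**Corollary 5.1.** *Let $\alpha\in\mathcal E^+$ satisfy $(*)$. Then $E_{nn}(\alpha)$ is Zariski closed. If $\alpha$ is rational, its volume is rational, and the function $x\mapsto\nu(\alpha,x)$ takes finitely many values, all rational.*

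*Proof*: set $F:=N(p^*\alpha)$. Then $-F$ is $p$-nef and $\nu(\alpha,x)=\mathrm{ord}_x(F)$. By the negativity lemma, $E_{nn}(\alpha)$ is the image of the support of $F$. If $rF$ is integral, the minimal multiplicities lie in $\frac1r\mathbf Z$, and they are bounded by (2.2). The volume equals $(\alpha_Y)^n$ by [Bou02], 3.22, qed.

### 5.2 Big classes

The next statement does not depend on theorem 2.6.

**Corollary 5.2.** *Let $\alpha$ be a big class on a projective manifold $X$.*

(i) *If $K_X\cdot C\le0$ for every curve $C\subset E_{nn}(Z(\alpha))$, then $\alpha$ admits a Zariski decomposition.*

(ii) *If $\alpha=c_1(L)$, and $K_X\cdot C\le0$ for every curve in the non-Kähler locus of $\alpha$, then the section ring of $L$ is finitely generated.*

*Proof*: (i) Theorem 4.1 applies to the big class $Z(\alpha)$. Every positive current in $\alpha$ dominates $N(\alpha)$, so
$$\nu(\alpha,v)=\nu(Z(\alpha),v)+v(N(\alpha)).$$
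Hence $Z(p^*\alpha)=Z(p^*Z(\alpha))$, which is nef for a suitable $p$.

(ii) By [Bou02], 3.19, some Kähler current in $\alpha$ is singular exactly along the non-Kähler locus. For small $\tau>0$, the class $\alpha-\tau H$ is thus pseudo-effective, with non-nef locus inside that set. It satisfies $(*)$ with $a=0$ and $\Delta=0$. Proposition 3.3, with $t_0=\tau$, gives a minimal model on which a positive multiple of $L_Y$ is numerically a klt adjoint divisor. The nef and big divisor $L_Y$ is then semi-ample by the base point free theorem ([BCHM10], 3.9.1). It has the same section ring as $L$, qed.

### 5.3 Manifolds with nef anticanonical class

If $-(K_X+\Delta)$ is nef for a klt boundary $\Delta$, then $(*)$ holds with $a=0$ for every pseudo-effective class. Each pseudo-effective line bundle on $X$ thus has a rational Zariski decomposition. The result is moreover uniform on rational polytopes.

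**Theorem 5.3.** *Assume that $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is nef. Let $\Pi$ be a rational polytope of pseudo-effective classes. There is a single modification $p:W\to X$ such that $Z(p^*\beta)$ is nef for all $\beta\in\Pi$. The map $\beta\mapsto N(p^*\beta)$ is piecewise linear over $\mathbf Q$ on $\Pi$.*

*Proof*: for each $\beta\in\Pi$, fix a model $Y_\beta$ given by theorem 4.1. We first claim that every $\alpha\in\Pi$ has a neighbourhood $U$ in $\Pi$ such that $Y_\beta$ is adapted to $\alpha$ for all $\beta\in U$.

Let $\beta_i\to\alpha$ in $\Pi$, and set $Y_i:=Y_{\beta_i}$. Since $\Pi$ is a polytope, we can write $\beta_i=(1-\delta_i)\alpha+\delta_i\beta_i'$ with $\beta_i'\in\Pi$ and $0\le\delta_i\to0$. Lemma 2.3 and (2.2) give, for some constant $c$,
$$(1-\delta_i)\,e_{Y_i}(\alpha,v)\ge\nu(\beta_i,v)-c\,\delta_iA_X(v).$$
For fixed $t>0$, the class $\alpha_t-\beta_i$ is eventually ample, and then $\nu(\beta_i,\cdot)\ge\nu(\alpha_t,\cdot)$. By lemma 2.1, $d_{Y_i}(\alpha)\to0$. Thus proposition 4.3 applies.

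We next check that the conclusion of lemma 3.4 holds for $Y=Y_i$. As $M$ is nef and $a=0$, the proof of lemma 3.2 (ii) works with any ample class $\eta$ on $Y$ in place of $m\alpha_{t,Y}$. It gives klt pairs with $K_Y+B\equiv\eta+G$.

Suppose that $\alpha_Y$ is negative on an extremal ray $R$. Fix $\varepsilon>0$ with $d_Y(\varepsilon\alpha)\le\kappa$. As in lemma 3.4, we can take $G\equiv(\varepsilon\alpha+\delta H)_Y$ for small $\delta$. For $\delta$ and $\eta$ small, $R$ is then $(K_Y+B)$-negative, so it contains a curve. The proof of lemma 3.4 applies to a curve of least degree in $R$, upon letting $\eta\to0$. The argument of section 4.4 now shows that $\alpha_{Y_i}$ is nef for $i$ large.

By proposition 4.3, the numbers $e_{Y_i}(\alpha,\mathrm{ord}_D)$ lie in a finite set as $i$ and the prime $D\subset X$ vary. They are at least $-d_{Y_i}(\alpha)$, hence non-negative for $i$ large. So $F_{Y_i}(\alpha)$ has an effective push-forward to $X$, and it is effective by the negativity lemma. This proves the claim.

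We now show, by induction on $\dim\Pi$, that there is a finite set $\Phi\subset\Pi$ such that every class of $\Pi$ has an adapted model $Y_\beta$ with $\beta\in\Phi$. This is clear for a point. Given $\alpha\in\Pi$, choose a rational polytope $\Pi'\subset U$ which is a neighbourhood of $\alpha$ in $\Pi$. By induction, finitely many $Y_\beta$ with $\beta\in\partial\Pi'$ suffice for the boundary of $\Pi'$. They are all adapted to $\alpha$. The classes to which a given model is adapted form a convex set, so these models suffice for the whole of $\Pi'$. Compactness of $\Pi$ completes the induction.

Let $W$ be a common resolution of $X$ and of the $Y_\beta$, $\beta\in\Phi$. By lemma 2.3, for each $\alpha\in\Pi$ the class $Z(p^*\alpha)$ is nef and
$$N(p^*\alpha)=\max_{\beta\in\Phi}F_{Y_\beta}(\alpha),$$
coefficient by coefficient. Each $F_{Y_\beta}$ is linear and defined over $\mathbf Q$, qed.

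**Remark**: let $c_1(X)=0$. By theorem 4.1 (ii), every rational class in the modified nef cone becomes nef on a model isomorphic to $X$ in codimension 1, even if it lies on the boundary of the pseudo-effective cone. The generalized abundance theorem of [OAI26b] says in particular that a nef $\mathbf Q$-divisor on a klt variety with numerically trivial canonical class is numerically semi-ample. Together with theorem 4.1, it implies that every pseudo-effective line bundle on $X$ is numerically equivalent to an effective $\mathbf Q$-divisor.

### 5.4 The examples of Cutkosky, Nakayama and Lesieutre

*The boundary cannot be merely log canonical.* Let $X$ be the projectivization of a direct sum of line bundles on an abelian surface, and let $\Delta$ be the sum of the coordinate hyperplanes. Then $(X,\Delta)$ is log canonical and $K_X+\Delta\sim0$, so the numerical part of $(*)$ holds for every class. On such a threefold, Cutkosky found a big line bundle with irrational negative part ([Cut86]; see [Bou02], section 5.3.1). On such a fourfold, Nakayama found a big class with no Zariski decomposition ([Nak04], IV.2.10).

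*The cone $\mathcal E^+$ cannot be replaced by its closure.* Let $X$ be the blow-up of $\mathbf P^3$ at nine very general points. Lesieutre [Les14] constructs a real pseudo-effective class $\alpha$ on $X$ whose non-nef locus is a Zariski dense countable union of curves. It has no Zariski decomposition, since such a decomposition would confine the non-nef locus to the image of a divisor.

Yet $\alpha$ satisfies $(*)$ with $a=0$ and $\Delta=0$. Indeed, it is the dominant eigenvector for the action of a standard Cremona transformation followed by a permutation of the points. It is thus a limit of transforms $\beta_i$ of ample classes under compositions of Cremona transformations, each of which is the flop of six curves. By lower semi-continuity, $E_{nn}(\alpha)$ lies in the union of the sets $E_{nn}(\beta_i)$. A curve in this union has a strict transform which is flopped at some step. Flops preserve the canonical degree of the curves which are not flopped, so every curve in $E_{nn}(\alpha)$ is $K_X$-trivial.
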